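\documentclass[reqno,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{ass}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\p}{\partial}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\d}{\,\mathrm{d}}

\begin{document}
\title{Plane Waves Always Scatter from a Homogeneous Inclusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask whether a penetrable inclusion with a constant refractive index can leave an incident plane wave undisturbed, and we prove that it cannot. In every dimension $d\ge2$, the far field pattern is nonzero for every wave number, every incident direction, every index $n\ne0,1$ and every compact inclusion of positive measure with connected complement. No convexity or boundary regularity is needed. We also find all non-scattering plane waves for anisotropic acoustic inclusions, for isotropic and uniaxial dielectrics, and for isotropic elastic inclusions. The proof continues an orthogonality identity from a shifted sphere to the complex domain, and combines it with a symmetry property of the polynomial divisors of the Fourier transform of the inclusion. We further obtain a shape-independent lower bound on the near field, and a result for point sources that holds at all wave numbers.
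\end{abstract}

\section{Introduction}
This work concerns the visibility of a penetrable body under a single incident wave. Let $D\subset\R^d$ ($d\ge2$) be a compact set, $A$ a real symmetric positive definite matrix and $n\in\C\setminus\{0\}$. Set $A_D=I+(A-I)\one_D$ and $n_D=1+(n-1)\one_D$, where $\one_D$ is the indicator function of $D$. For a wave number $k>0$ and an incident wave $u^i$ with $\Delta u^i+k^2u^i=0$, the total field $u\in H^1_{\rm loc}(\R^d)$ satisfies
\begin{equation}\label{eq:model}
\left\{\begin{aligned}
\nabla\cdot(A_D\nabla u)+k^2n_Du&=0,&&\mbox{in }\R^d,\\
u&=u^i+u^s,&&\mbox{in }\R^d,\\
r^{\frac{d-1}2}(\p_ru^s-\ii ku^s)&\to0,&&\mbox{as }r=|x|\to\infty.
\end{aligned}\right.
\end{equation}
The far field pattern $u^\infty$ is defined by $u^s(x)=e^{\ii kr}r^{-\frac{d-1}2}(u^\infty(x/r)+O(r^{-1}))$. We call $u^i$ \emph{non-scattering} if \eqref{eq:model} has a solution with $u^\infty\equiv0$.

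Problem \eqref{eq:model} is the standard model for time-harmonic sound waves meeting a homogeneous inclusion \cite{CK}. A non-scattering wave carries no information about the inclusion to an outside observer, and such waves obstruct the sampling methods of inverse scattering \cite{CCH}. They do exist. For a ball with $A=I$ and $n>1$, there are infinitely many wave numbers at which a regular spherical wave does not scatter. The most common illumination, however, is a plane wave, and this leads to the following problem.
\begin{itemize}
\item[\bfseries (NS):] Let $A=I$ and $n\ne1$. Are there an inclusion $D$ with connected complement, a wave number $k>0$ and a direction $\omega_0\in\Sp^{d-1}$ for which $u^i(x)=e^{\ii k\omega_0\cdot x}$ is non-scattering?
\end{itemize}

Most work on non-scattering waves exploits a singular point of $\p D$. Bl\aa sten, P\"aiv\"arinta and Sylvester \cite{BPS} proved that a rectangular corner scatters every incident wave. Other corners and edges are treated in \cite{EH}, and electromagnetic and elastic corners in \cite{BLX,DLS}. Cakoni and Vogelius \cite{CV} and Salo and Shahgholian \cite{SS} introduced free boundary methods, which were extended to anisotropic media in \cite{CVX}. Their results imply that a Lipschitz inclusion in \textbf{(NS)} must have an analytic boundary. These arguments are local, so they cannot exclude analytic boundaries.

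Much less is known for smooth inclusions. Vogelius and Xiao \cite{VX} showed that a smooth strictly convex planar inclusion has at most finitely many wave numbers at which a plane wave of a given direction does not scatter. Hovsepyan and Vogelius treated classes of analytic and piecewise analytic planar inclusions in \cite{HV1}. In \cite{HV2} they formulated the plane wave question as a relative of the Pompeiu problem, and gave sufficient conditions for scattering in the plane that involve $k$, $n$ and the geometry of $D$. Here we answer \textbf{(NS)} in the negative, with no restriction on the dimension $d\ge2$, the wave number or the shape. We also treat anisotropic, electromagnetic and elastic inclusions; the statements are in Section \ref{sec:main}.

Our starting point is an idea that Hong, Jin and Kian \cite{HJK} used to recover a variable order in subdiffusion. They excite the medium by one exponential and test against all exponential solutions. This shows that the Fourier--Laplace transform of a piecewise constant unknown vanishes on a shifted sphere, and they continue this identity holomorphically to complex directions. For \textbf{(NS)} with $n>0$, the corresponding identity is (cf. Lemma \ref{lem:orth})
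\begin{equation}\label{eq:orth}
\int_De^{\ii kx\cdot(\omega_0+\sqrt n\,\omega)}\d x=0,\quad\forall\omega\in\Sp^{d-1}.
\end{equation}
The last step in \cite{HJK} is an asymptotic analysis of explicit formulas for balls and simplices. No such formulas exist for a general set, so we use the complex identity differently. It says that a quadratic polynomial divides $\widehat{\one_D}$ (cf. Lemmas \ref{lem:ext} and \ref{lem:div}), an observation familiar from the Pompeiu problem \cite{BST,Wil,Ber}. The new ingredient is that an elliptic divisor of $\widehat{\one_D}$ inherits every continuous linear symmetry of its principal part (cf. Lemma \ref{lem:sym}). We prove this by a multiplier argument in the tradition of Rellich \cite{Rel}. The sphere in \eqref{eq:orth} must then be centered at the origin, which is false. Working with divisors also lets us handle contrasts in the leading coefficients, as well as systems.

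Section \ref{sec:main} states and discusses the results. Section \ref{sec:prelim} contains the orthogonality identity, its holomorphic extension and the division lemma. Plane waves are treated in Section \ref{sec:plane}, and near fields and point sources in Section \ref{sec:near}. Throughout, $\xi\cdot\zeta=\sum_j\xi_j\zeta_j$ is bilinear on $\C^d$, $(f,g)=\int f\overline g\d x$, and $\|\cdot\|$ is the $L^2(\R^d)$ norm. For compactly supported $f$ we write $\widehat f(\xi)=\int f(x)e^{-\ii x\cdot\xi}\d x$, $\xi\in\C^d$. We set $F=\widehat{\one_D}$.

\section{Main results and discussions}\label{sec:main}
We need only one condition on the inclusion.
\begin{ass}\label{ass:D}
The set $D\subset\R^d$, $d\ge2$, is compact, its Lebesgue measure $|D|$ is positive, and $\R^d\setminus D$ is connected.
\end{ass}
The set $D$ may be disconnected, and its boundary may have positive measure. Our definition of non-scattering does not presuppose that the direct problem is uniquely solvable, and neither do the proofs.

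\subsection{Acoustic plane waves}
The first result settles \textbf{(NS)} together with its anisotropic version.
\begin{theorem}\label{thm:acoustic}
Let Assumption \ref{ass:D} hold, and let $k>0$ and $\omega_0\in\Sp^{d-1}$. The plane wave $u^i(x)=e^{\ii k\omega_0\cdot x}$ is non-scattering for \eqref{eq:model} if and only if
$$n=1\quad\mbox{and}\quad A\omega_0=\omega_0.$$
In particular, an isotropic inclusion that differs from the background scatters every plane wave at every wave number.
\end{theorem}
In the exceptional case $u^i$ itself solves \eqref{eq:model}, so it does not interact with the inclusion. Theorem \ref{thm:acoustic} thus rules out any complete cancellation by interference. It replaces the finite exceptional set of \cite{VX} by the empty set, and it removes the restrictions on the dimension, the geometry and the parameters in \cite{VX,HV2}. We know of no earlier result that covers all smooth convex inclusions at all wave numbers, even in the plane.

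For $A=I$ and $n>0$, the theorem follows from \eqref{eq:orth} and the next result.
\begin{theorem}\label{thm:sphere}
Let Assumption \ref{ass:D} hold. Then $c=0$ in each of the following cases:
\begin{itemize}
\item[\rm(a)] $F$ vanishes on $\{\xi\in\C^d:(\xi-c)\cdot(\xi-c)=\lambda\}$, where $c\in\C^d$ and $\lambda\in\C\setminus\{0\}$;
\item[\rm(b)] $F$ vanishes on a nonempty relatively open subset of a sphere in $\R^d$ with center $c$ and positive radius.
\end{itemize}
\end{theorem}
For polytopes, spheres in the zero set of $F$ were excluded by means of explicit formulas in \cite{MR}, and with arbitrary centers in \cite{KP}. For general sets the case $c=0$ does occur, for example for balls. Deciding when it occurs is the Pompeiu problem, which we do not address.

\begin{remark}
Other scatterers cannot hide the inclusion. Suppose that the medium is also modified in a compact set $D'$ disjoint from $D$, and that $\R^d\setminus(D\cup D')$ is connected. If $u^\infty\equiv0$, then $u^s=0$ off $D\cup D'$. Replacing $u^s$ by zero near $D'$ gives a solution of \eqref{eq:model} with zero far field, and Theorem \ref{thm:acoustic} applies.
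\end{remark}

\begin{remark}
Theorem \ref{thm:acoustic} fails for $d=1$: take $A=1$ and $D=[0,\ell]$ with $k\ell$ and $k\sqrt n\ell$ in $2\pi\mathbb{N}$. It also fails for a variable real index, by an amplitude--phase construction of the kind used in \cite{Phi}. Let $S=x_1+s$, where $0\ne s\in C_c^\infty(\R^d;\R)$ is odd in $x_1$ and $\p_1S>0$. Let $m>0$ solve $\nabla\cdot(m\nabla S)=0$ with $m=1$ for $x_1\ll0$. Uniqueness for this transport equation shows that $m$ is even in $x_1$, so $m-1$ has compact support. Then $u=\sqrt m\,e^{\ii kS}$ equals $e^{\ii kx_1}$ outside a compact set, and it solves the Helmholtz equation with the real index $|\nabla S|^2-\Delta\sqrt m/(k^2\sqrt m)$. We do not know whether an inclusion with a cavity can be non-scattering for a plane wave.
\end{remark}

\subsection{Electromagnetic and elastic plane waves}
Let $d=3$, and define $\varepsilon_D$ and $\mu_D$ in the same way as $A_D$ and $n_D$. We consider fields $E,H\in L^2_{\rm loc}(\R^3)^3$ with
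\begin{equation}\label{eq:maxwell}
\nabla\times E=\ii k\mu_DH,\qquad\nabla\times H=-\ii k\varepsilon_DE,\qquad\mbox{in }\R^3.
\end{equation}
The incident wave is $(E^i,H^i)=(E_0,H_0)e^{\ii k\omega_0\cdot x}$, where $0\ne E_0\in\C^3$, $E_0\cdot\omega_0=0$ and $H_0=\omega_0\times E_0$. It is non-scattering if \eqref{eq:maxwell} has a solution whose scattered part satisfies the Silver--M\"uller condition and has zero far field.
\begin{ass}\label{ass:em}
The permeability $\mu$ is a nonzero complex number. In some orthonormal basis of $\R^3$, the permittivity is $\varepsilon=\operatorname{diag}(\varepsilon_o,\varepsilon_o,\varepsilon_e)$ with $\varepsilon_o\in\C\setminus\{0\}$ and $\varepsilon_e/\varepsilon_o>0$.
\end{ass}
\begin{theorem}\label{thm:em}
Let Assumptions \ref{ass:D} and \ref{ass:em} hold. The wave $(E^i,H^i)$ is non-scattering if and only if $\mu=1$ and $\varepsilon E_0=E_0$.
\end{theorem}

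For elastic waves in $\R^d$, the background has density $1$ and an isotropic elasticity tensor $\mathsf C^0$ with Lam\'e constants $\mu_0>0$ and $\lambda_0>-2\mu_0$. The inclusion has a constant density $\rho>0$ and a constant real tensor $\mathsf C$ with the usual symmetries. With $\mathsf C_D=\mathsf C^0+(\mathsf C-\mathsf C^0)\one_D$ and $\rho_D=1+(\rho-1)\one_D$, the displacement $u\in H^1_{\rm loc}(\R^d)^d$ satisfies
\begin{equation}\label{eq:elastic}
\nabla\cdot(\mathsf C_D\nabla u)+k^2\rho_Du=0,\quad\mbox{in }\R^d.
\end{equation}
The incident wave $u^i=u_0e^{\ii a\cdot x}$, with $u_0\ne0$ and $a\in\R^d\setminus\{0\}$, is a pressure or shear wave of the background. It is non-scattering if \eqref{eq:elastic} has a solution whose scattered part satisfies the Kupradze condition and has zero pressure and shear far fields.
\begin{ass}\label{ass:el}
The matrix $\Gamma(\xi)_{il}=\sum_{j,m}\mathsf C_{ijlm}\xi_j\xi_m$ is positive definite for all $\xi\in\R^d\setminus\{0\}$. The tensor $\mathsf C$ is invariant under a one-parameter group of rotations that does not fix $a$.
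\end{ass}
\begin{theorem}\label{thm:el}
Let Assumptions \ref{ass:D} and \ref{ass:el} hold. The wave $u^i$ is non-scattering if and only if $\rho=1$ and $(\mathsf C-\mathsf C^0)(u_0\otimes a)=0$.
\end{theorem}
The symmetry condition holds for every $a$ if $\mathsf C$ is isotropic, and for every $a$ off the axis if $\mathsf C$ is transversely isotropic. Hence an isotropic inclusion that differs from the background scatters every plane pressure wave. It scatters every plane shear wave unless it differs only in the Lam\'e constant $\lambda$. Unlike \cite{BLX,DLS}, Theorems \ref{thm:em} and \ref{thm:el} need no corner, but they concern plane waves only. Biaxial crystals and general elasticity tensors are not covered.

\subsection{Near fields and point sources}
We return to \eqref{eq:model} with $A=I$ and $0<n\ne1$. Let $B_R(x)$ be the open ball with center $x$ and radius $R$, and write $B_R=B_R(0)$. The next result bounds the scattered field outside the inclusion from below. It does not need Assumption \ref{ass:D}.
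\begin{theorem}\label{thm:near}
Let $A=I$ and $0<n\ne1$. There is $c>0$, depending only on $d$, $k$, $n$ and $R$, such that for every measurable $D\subset B_R$ and every incident wave $e^{\ii k\omega_0\cdot x}$,
$$\sum_{|\alpha|\le2}\|\p^\alpha u^s\|_{L^2(B_{2R}\setminus D)}\ge c|D|^2.$$
\end{theorem}
Finally, let $d=3$ and consider the point source $u^i(x)=e^{\ii k|x-z|}/|x-z|$ with $z\notin D$. The equation in \eqref{eq:model} is then imposed away from $z$, and $u^s$ is smooth near $z$.
\begin{theorem}\label{thm:point}
Let $d=3$, $A=I$ and $0<n\ne1$. Let Assumption \ref{ass:D} hold with $D\subset\overline{B_R(x_0)}$. If
$$|z-x_0|\ge3R\max(1,n)^{1/4},$$
then the point source at $z$ scatters at every wave number $k>0$.
\end{theorem}
The required distance does not depend on $k$. Theorem \ref{thm:point} is therefore not a perturbation of Theorem \ref{thm:acoustic}, since for large $k$ the incident wave is far from every plane wave on $B_R(x_0)$.

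\section{Preliminary results}\label{sec:prelim}
Assumption \ref{ass:D} is in force in this section and the next. We begin with the orthogonality identity, in a form valid for complex frequencies.
\begin{lemma}\label{lem:orth}
Let $a=k\omega_0$, and let $u$ solve \eqref{eq:model} with $u^i=e^{\ii a\cdot x}$ and $u^\infty\equiv0$. Then $u^s$ is supported in $D$, and
\begin{equation}\label{eq:FL}
(\xi\cdot A\xi-k^2n)\,\widehat{u^s}(\xi)=\big(k^2(n-1)-\xi\cdot(A-I)a\big)F(\xi-a),\quad\forall\xi\in\C^d.
\end{equation}
In particular, \eqref{eq:orth} holds if $A=I$ and $0<n\ne1$.
\end{lemma}
\begin{proof}
By Rellich's lemma \cite{CK}, $u^s$ vanishes outside a large ball. It solves the Helmholtz equation in the connected open set $\R^d\setminus D$, so it is real analytic there, and hence zero. Thus $A_D\nabla u^s=A\nabla u^s$ and $n_Du^s=nu^s$, and \eqref{eq:model} becomes
$$\nabla\cdot(A\nabla u^s)+k^2nu^s=-\nabla\cdot\big(\one_D(A-I)\nabla u^i\big)-k^2(n-1)\one_Du^i,\quad\mbox{in }\R^d.$$
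All terms have compact support, and the Fourier--Laplace transform gives \eqref{eq:FL}. The choice $\xi=-k\sqrt n\,\omega$ gives \eqref{eq:orth}.
\end{proof}

For a polynomial $P$, let $Z(P)=\{\xi\in\C^d:P(\xi)=0\}$. Irreducibility always refers to $\C[\xi]$. We use the following standard fact \cite[(2.33) and (4.16)]{Mum}: if $P$ is irreducible, then every nonempty Zariski open subset of $Z(P)$ is connected and dense in $Z(P)$ for the Euclidean topology.

The next lemma is the holomorphic extension step of \cite{HJK}, written without angular coordinates.
\begin{lemma}\label{lem:ext}
Let $P(\xi)=(\xi-c)\cdot(\xi-c)-\lambda$ with $c\in\R^d$ and $\lambda>0$. An entire function that vanishes on a nonempty relatively open subset of $Z(P)\cap\R^d$ vanishes on $Z(P)$.
\end{lemma}
\begin{proof}
Since $d\ge2$ and $\lambda\ne0$, the polynomial $P$ is irreducible and $\nabla P\ne0$ on $Z(P)$. So $Z(P)$ is a connected complex manifold. Near a point of the given subset, and after relabeling the coordinates, it is a graph $\xi_d=g(\xi')$, where $g$ is holomorphic and is real for real $\xi'$. The restriction of the function to this graph vanishes for real $\xi'$, hence also for nearby complex $\xi'$. The identity theorem on $Z(P)$ finishes the proof.
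\end{proof}

A polynomial $P$ of degree $m\ge1$ is \emph{elliptic} if its principal part $P_m$ has no zero in $\R^d\setminus\{0\}$. Nonconstant factors of an elliptic polynomial are elliptic.
\begin{lemma}\label{lem:div}
Let $P$ be a polynomial of degree $m\ge1$.
\begin{itemize}
\item[\rm(a)] If $P$ is irreducible and $F=0$ on $Z(P)$, then $F/P$ is entire.
\item[\rm(b)] If $P$ is elliptic and $F/P$ is entire, then $F=P\widehat v$ for some nonzero $v\in H^m(\R^d)$ supported in $D$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) The quotient is holomorphic off the set $\{P=0,\ \nabla P=0\}$. As $P$ is irreducible, this set has complex codimension at least two. It is therefore removable, by the second Riemann extension theorem.

(b) For a compactly supported distribution $f$, the equation $P(-\ii\nabla)v=f$ has a compactly supported solution if and only if $\widehat f/P$ is entire \cite[Theorem 7.3.2]{Hor}. We apply this to $f=\one_D$. Since $|P(\xi)|\ge c|\xi|^m$ for large real $\xi$ and $F\in L^2(\R^d)$, we have $v\in H^m(\R^d)$. In $\R^d\setminus D$, the function $v$ solves a homogeneous elliptic equation with constant coefficients, so it is real analytic there \cite[Theorem 8.6.1]{Hor}. It vanishes near infinity, and $\R^d\setminus D$ is connected. Hence $v=0$ off $D$. Finally, $v\ne0$ because $|D|>0$.
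\end{proof}

For a real $d\times d$ matrix $T$, let $X_T=(T\xi)\cdot\nabla_\xi$. This operator maps homogeneous polynomials of a given degree to homogeneous polynomials of the same degree.
\begin{definition}\label{def:adm}
An elliptic polynomial $p$ is admissible for $a\in\R^d$ if $p(0)\ne0$ and there is a real matrix $T$ with $X_Tp=0$ and $Ta\ne0$.
\end{definition}
\begin{lemma}\label{lem:quad}
Let $A$ be real, symmetric and positive definite, and let $\lambda\in\C\setminus\{0\}$. Then $\xi\cdot A\xi-\lambda$ is admissible for every $a\ne0$.
\end{lemma}
\begin{proof}
Since $d\ge2$, there is a real skew-symmetric matrix $S$ with $Sa\ne0$. For $T=A^{-1}S$ we have $Ta\ne0$ and $X_T(\xi\cdot A\xi)=2S\xi\cdot\xi=0$.
\end{proof}

\section{Plane waves}\label{sec:plane}
\subsection{Proofs of Theorems \ref{thm:acoustic} and \ref{thm:sphere}}
We need two lemmas, which are proved in Section \ref{sec:lemmas}. The first is the symmetry property of divisors.
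\begin{lemma}\label{lem:sym}
Let $P$ be an elliptic polynomial of degree $m\ge1$ such that $F/P$ is entire.
\begin{itemize}
\item[\rm(a)] We have $P(0)\ne0$, and $P/P(0)$ has real coefficients.
\item[\rm(b)] If $T$ is a real matrix with $X_TP_m=0$, then $X_TP=0$.
\end{itemize}
\end{lemma}
The second lemma reduces non-scattering to an algebraic condition in which $D$ no longer appears.
\begin{lemma}\label{lem:alg}
Let $a\in\R^d$. Let $M$ be a square matrix of polynomials whose determinant is a product of polynomials admissible for $a$, and let $b$ be a vector of polynomials. If a vector $W$ of entire functions satisfies
\begin{equation}\label{eq:MW}
M(\xi)W(\xi)=b(\xi)F(\xi-a),\quad\forall\xi\in\C^d,
\end{equation}
then $MV=b$ for some vector $V$ of polynomials.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
Lemma \ref{lem:ext} reduces (b) to (a). In case (a), the polynomial $P=(\xi-c)\cdot(\xi-c)-\lambda$ is irreducible and elliptic, and $F/P$ is entire by Lemma \ref{lem:div}(a). Every real skew-symmetric $T$ satisfies $X_T(\xi\cdot\xi)=0$. Lemma \ref{lem:sym}(b) gives $0=X_TP=-2T\xi\cdot c$ for all such $T$ and all $\xi$. Since $d\ge2$, it follows that $c=0$.
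\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:acoustic}]
If $n=1$ and $A\omega_0=\omega_0$, then $A_D\nabla u^i=\nabla u^i$, so $u=u^i$ solves \eqref{eq:model}. Conversely, let $u^i$ be non-scattering. By Lemma \ref{lem:orth}, the identity \eqref{eq:MW} holds with
$$a=k\omega_0,\qquad M(\xi)=\xi\cdot A\xi-k^2n,\qquad b(\xi)=k^2(n-1)-\xi\cdot(A-I)a.$$
By Lemmas \ref{lem:quad} and \ref{lem:alg}, $M$ divides $b$. Since $M$ has degree two and $b$ has degree at most one, $b=0$. This means that $n=1$ and $A\omega_0=\omega_0$.
\end{proof}

\subsection{Proofs of Lemmas \ref{lem:sym} and \ref{lem:alg}}\label{sec:lemmas}
\begin{proof}[Proof of Lemma \ref{lem:sym}]
Write $F=P\widehat v$ as in Lemma \ref{lem:div}(b). Since $F(0)=|D|>0$, we have $P(0)\ne0$, and we may assume $P(0)=1$. The function $\widehat v$ is entire and not identically zero, so it is nonzero almost everywhere on $\R^d$.

Let $h\in L^2(\R^d)$ be supported in $D$ and satisfy $\widehat h(0)=0$. Plancherel's theorem gives
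\begin{equation}\label{eq:test}
\int_{\R^d}P\,\widehat v\,\overline{\widehat h}\d\xi=(2\pi)^d\int_D\overline h\d x=(2\pi)^d\,\overline{\widehat h(0)}=0.
\end{equation}
Both assertions follow from suitable choices of $h$.

\smallskip\noindent
(a) Write $P=P'+\ii P''$, where $P'$ and $P''$ have real coefficients. Then $P''(0)=0$ and $\deg P''\le m$, so we may take $h=P''(-\ii\nabla)v$. The imaginary part of \eqref{eq:test} reads $\int(P'')^2|\widehat v|^2\d\xi=0$. Hence $P''=0$.

\smallskip\noindent
(b) Let $Q=X_TP$. By (a), $Q$ has real coefficients. Moreover $Q(0)=0$, and $\deg Q\le m-1$ because $X_TP_m=0$. Define $h$ by
$$\widehat h=2Q\,X_T\widehat v+(X_TQ+Q\operatorname{tr}T)\,\widehat v.$$
The polynomials $Q(\xi)(T\xi)_j$ have degree at most $m$, and $\p_{\xi_j}\widehat v$ is the transform of $-\ii x_jv$. Thus $h$ is a linear combination of derivatives of order at most $m$ of $v$ and of the functions $x_jv$. All of these functions belong to $H^m(\R^d)$ and are supported in $D$. So $h\in L^2(\R^d)$ is supported in $D$. Also $\widehat h(0)=0$, since $Q$ and $X_TQ$ vanish at the origin. Hence \eqref{eq:test} applies.

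On $\R^d$ we have
$$\Re\big(\widehat v\,\overline{\widehat h}\big)=Q\,X_T|\widehat v|^2+(X_TQ+Q\operatorname{tr}T)|\widehat v|^2=\nabla_\xi\cdot\big(Q|\widehat v|^2\,T\xi\big).$$
Consequently the smooth vector field $Y=PQ|\widehat v|^2\,T\xi$ satisfies
\begin{equation}\label{eq:divY}
\nabla_\xi\cdot Y=\Re\big(P\,\widehat v\,\overline{\widehat h}\big)+Q^2|\widehat v|^2.
\end{equation}
Both terms on the right are integrable. So is $Y$, because $|Y|\le C(1+|\xi|)^{2m}|\widehat v|^2$ and $v\in H^m(\R^d)$. Therefore $\int\nabla_\xi\cdot Y\d\xi=0$. Now \eqref{eq:test} and \eqref{eq:divY} yield $\int Q^2|\widehat v|^2\d\xi=0$, and so $Q=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:alg}]
By Cramer's rule, $M^{-1}b=V/q$, where $V$ is a vector of polynomials and $q$ divides $\det M$. After cancellation, no irreducible factor of $q$ divides all components of $V$. From \eqref{eq:MW} we get
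\begin{equation}\label{eq:qW}
q(\xi)W(\xi)=V(\xi)F(\xi-a),\quad\forall\xi\in\C^d.
\end{equation}
It suffices to show that $q$ is constant. Suppose instead that $q$ has an irreducible factor $p$, of degree $m\ge1$.

Choose a component $V_j$ that is not divisible by $p$. By the Nullstellensatz, the set $Z(p)\cap\{V_j\ne0\}$ is nonempty, and hence dense in $Z(p)$. By \eqref{eq:qW}, $F(\cdot-a)$ vanishes on this set, and so on all of $Z(p)$. Put $P(\xi)=p(\xi+a)$. Lemma \ref{lem:div}(a) shows that $F/P$ is entire.

The polynomial $p$ divides an admissible factor $\widetilde p$ of $\det M$. In particular, $p$ is elliptic and $p(0)\ne0$. Let $T$ be a real matrix with $X_T\widetilde p=0$ and $Ta\ne0$. Write $\widetilde p=p^sg$, where $s\ge1$ and $p$ does not divide $g$. Then $sgX_Tp=-pX_Tg$, so $p$ divides $X_Tp$. Comparing degrees gives $X_Tp=\tau p$ for a constant $\tau$, and evaluation at the origin gives $\tau=0$. Thus $X_Tp=0$, and in particular $X_Tp_m=0$.

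Since $P_m=p_m$, Lemma \ref{lem:sym}(b) gives $X_TP=0$. We have therefore shown that
$$T\xi\cdot\nabla p(\xi+a)=0\quad\mbox{and}\quad T(\xi+a)\cdot\nabla p(\xi+a)=0,\quad\forall\xi\in\C^d.$$
Subtracting, we find $Ta\cdot\nabla p\equiv0$, and hence $Ta\cdot\nabla p_m\equiv0$. Euler's identity at the real point $Ta\ne0$ gives $mp_m(Ta)=0$. This contradicts the ellipticity of $p$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:em} and \ref{thm:el}}
In both theorems the stated conditions make the incident wave a solution of the full system, so only their necessity needs proof. As in Lemma \ref{lem:orth}, Rellich's lemma and analyticity show that a scattered field with zero far field is supported in $D$.

\begin{proof}[Proof of Theorem \ref{thm:em}]
Let $a=k\omega_0$, and let $W=(W_1,W_2)$ be the Fourier--Laplace transform of $(E-E^i,H-H^i)$. Then \eqref{eq:maxwell} gives
\begin{align*}
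\xi\times W_1-k\mu W_2&=k(\mu-1)H_0\,F(\xi-a),\\
k\varepsilon W_1+\xi\times W_2&=-k(\varepsilon-I)E_0\,F(\xi-a).
\end{align*}
This is \eqref{eq:MW} with a $6\times6$ matrix $M$ and a constant vector $b$. We work in the basis of Assumption \ref{ass:em}, and set $\alpha=k^2\mu\varepsilon_o$ and $\beta=k^2\mu\varepsilon_e$. The two upper blocks of $M$ commute, so
$$\det M=\det\big(\xi\xi^\top-(\xi\cdot\xi)I+k^2\mu\varepsilon\big)=\alpha\,(\xi\cdot\xi-\alpha)\Big(\xi_1^2+\xi_2^2+\frac\beta\alpha\xi_3^2-\beta\Big).$$
Since $\beta/\alpha>0$, both quadratic factors are admissible by Lemma \ref{lem:quad}. Lemma \ref{lem:alg} gives a polynomial vector $V$ with $MV=b$.

Suppose that $V\ne0$. Let $(e,h)$ be its homogeneous part of highest degree $N$. The terms of degree $N+1$ in $MV=b$ give $\xi\times e=\xi\times h=0$. If $N=0$, this already forces $e=h=0$. If $N\ge1$, we take the scalar product of both vector equations in $MV=b$ with $\xi$. The cross products drop out, and the terms of degree $N+1\ge2$ give $\xi\cdot h=\xi\cdot\varepsilon e=0$. For real $\xi\ne0$, the vectors $e(\xi)$ and $h(\xi)$ are multiples of $\xi$, while $\xi\cdot\xi\ne0$ and $\xi\cdot\varepsilon\xi\ne0$. So again $e=h=0$, a contradiction. Hence $V=0$ and $b=0$. As $H_0\ne0$, we conclude that $\mu=1$ and $\varepsilon E_0=E_0$.
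\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:el}]
Let $\sigma=(\mathsf C-\mathsf C^0)(u_0\otimes a)$, and let $W$ be the transform of $u-u^i$. The computation in Lemma \ref{lem:orth}, applied to \eqref{eq:elastic}, gives \eqref{eq:MW} with
$$M(\xi)=\Gamma(\xi)-k^2\rho I,\qquad b(\xi)=k^2(\rho-1)u_0-\sigma\xi.$$
The principal part of $\det M$ is $\det\Gamma$, so $\det M$ is elliptic. Also $\det M(0)\ne0$. Let $O_t=e^{tT}$ be the group in Assumption \ref{ass:el}, so that $Ta\ne0$. From $\Gamma(O_t\xi)=O_t\Gamma(\xi)O_t^\top$ we obtain $X_T\det M=0$. Thus $\det M$ is admissible for $a$, and Lemma \ref{lem:alg} gives a polynomial vector $V$ with $MV=b$.

The matrix $\Gamma(\xi)$ is invertible for real $\xi\ne0$. If $V\ne0$, then $MV$ would therefore have degree $\deg V+2$, whereas $\deg b\le1$. Hence $b=0$, that is, $\rho=1$ and $\sigma=0$.
\end{proof}

\section{Near fields and point sources}\label{sec:near}
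In this section $A=I$, $0<n\ne1$ and $\gamma=k^2(n-1)$. By elliptic regularity, $u^s\in H^2_{\rm loc}(\R^d)$. No division is needed now, and the multiplier of Lemma \ref{lem:sym} can be applied directly in the space variable. Up to a constant factor, its sum over the rotations of the $(x_1,x_j)$ planes is
$$\mathcal B=x_1\Delta-(x\cdot\nabla)\p_1-\tfrac{d-1}2\p_1.$$
This is a component of the Laplace--Runge--Lenz operator, a classical second order symmetry of the Helmholtz equation \cite{Mil}. We write $\nabla'=(\p_2,\dots,\p_d)$.

\begin{lemma}\label{lem:RL}
The operator $\mathcal B$ is formally symmetric. For every compactly supported $v\in H^2(\R^d)$ and every $\lambda\in\R$,
$$\int_{\R^d}\mathcal Bv\d x=0,\qquad\Im\big((\Delta+\lambda)v,\mathcal Bv\big)=0,\qquad2\Re(\p_1v,\mathcal Bv)=\|\nabla'v\|^2.$$
\end{lemma}
\begin{proof}
The formal adjoints of $x_1\Delta$, $(x\cdot\nabla)\p_1$ and $\p_1$ are $x_1\Delta+2\p_1$, $(x\cdot\nabla)\p_1+(d+1)\p_1$ and $-\p_1$, respectively. Hence $\mathcal B^*=\mathcal B$. Moreover,
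$$\mathcal B1=0,\qquad[\Delta,\mathcal B]=2\p_1\Delta-2\Delta\p_1=0,\qquad[\p_1,\mathcal B]=\Delta-\p_1^2.$$
For $v\in C_c^\infty(\R^d)$, these three relations give the three identities; for the last one, note that $2\Re(\p_1v,\mathcal Bv)=-([\p_1,\mathcal B]v,v)$. The general case follows by mollification.
\end{proof}

\subsection{Proof of Theorem \ref{thm:near}}
After a rotation, $\omega_0=\mathrm e_1$. Let $\eta$ be the left-hand side of the asserted inequality, and let $C$ denote constants that depend only on $d$, $k$, $n$ and $R$. Fix $\zeta\in C_c^\infty(B_{2R})$ with $\zeta=1$ on $B_R$, and set
$$v=\zeta e^{-\ii kx_1}u^s,\qquad\mathcal L=\Delta+2\ii k\p_1+\gamma,\qquad G=B_{2R}\setminus D.$$
Almost everywhere on $D$ we have $(\Delta+k^2n)u^s=-\gamma u^i$, which is the same as $\mathcal Lv=-\gamma$. On $G$ we have
$$\|\mathcal Lv\|_{L^2(G)}+\|\mathcal Bv\|_{L^2(G)}\le C\eta.$$
The three identities of Lemma \ref{lem:RL} now give
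$$k\|\nabla'v\|^2=\Im(\mathcal Lv,\mathcal Bv)=\Im\int_G(\mathcal Lv+\gamma)\overline{\mathcal Bv}\d x\le C(\eta+\eta^2).$$
By the Poincar\'e inequality in the variable $x_2$, it follows that $\|v\|^2\le C(\eta+\eta^2)$. On the other hand,
$$\gamma\int_{\R^d}v\d x=\int_{\R^d}\mathcal Lv\d x=-\gamma|D|+\int_G\mathcal Lv\d x.$$
Since $\gamma\ne0$, this gives $|D|\le C(\|v\|+\eta)$, and so $|D|^2\le C(\eta+\eta^2)$. This proves the assertion if $\eta\le1$. If $\eta>1$, then $\eta\ge|D|^2/|B_R|^2$. \qed

\subsection{Proof of Theorem \ref{thm:point}}
We choose coordinates with $z=0$ and $x_0=\ell\mathrm e_1$, $\ell>0$. Write $x=r\theta$ with $\theta\in\Sp^2$, and let $\nabla_\theta$ and $\Delta_\theta$ be the gradient and the Laplacian on $\Sp^2$. Since $\Delta_\theta\theta_1=-2\theta_1$, the operator
$$\mathcal K=\nabla_\theta\theta_1\cdot\nabla_\theta-\theta_1$$
is formally skew-symmetric. Hence $\mathcal G=\mathcal B+\ii k\mathcal K$ is formally symmetric on $\R^3\setminus\{0\}$.

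\begin{lemma}\label{lem:G}
If $w\in H^2(\R^3)$ has compact support in $\R^3\setminus\{0\}$, then
$$\Im\big((\Delta+k^2n)w,\mathcal Gw\big)=-k\int_{\R^3}\frac{\theta_1}{r^2}\big(|\nabla_\theta w|^2+|w|^2\big)\d x.$$
\end{lemma}
\begin{proof}
By mollification we may assume that $w$ is smooth. By Lemma \ref{lem:RL}, the left-hand side equals $-k\Re((\Delta+k^2n)w,\mathcal Kw)$. The operator $\p_r^2+2r^{-1}\p_r+k^2n$ is symmetric and commutes with $\mathcal K$, so it does not contribute to this real part. It remains to treat $r^{-2}\Delta_\theta$.

The Hessian of $\theta_1$ on $\Sp^2$ is $-\theta_1$ times the metric. Integration by parts on $\Sp^2$ therefore gives
\begin{align*}
\Re\int_{\Sp^2}\Delta_\theta w\,\nabla_\theta\theta_1\cdot\nabla_\theta\overline w\d\theta&=\int_{\Sp^2}\big(\theta_1+\tfrac12\Delta_\theta\theta_1\big)|\nabla_\theta w|^2\d\theta=0,\\
-\Re\int_{\Sp^2}\Delta_\theta w\,\theta_1\overline w\d\theta&=\int_{\Sp^2}\theta_1\big(|\nabla_\theta w|^2+|w|^2\big)\d\theta.
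\end{align*}
Adding these identities and integrating in $r$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:point}]
Suppose that $u^i=e^{\ii kr}/r$ is non-scattering. As in Lemma \ref{lem:orth}, the function $w=-u^s/\gamma\in H^2(\R^3)$ is supported in $D$, and
\begin{equation}\label{eq:w}
(\Delta+k^2n)w=\one_Du^i.
\end{equation}
In particular $w\ne0$. Put $N=\max(1,n)$ and $t=R/\ell$. The hypothesis says that $t^{-2}\ge9\sqrt N$, and so $t\le\frac13$.

We first bound $\nabla w$. Testing \eqref{eq:w} with $u^i$ gives $\gamma(w,u^i)=\|u^i\|_{L^2(D)}^2$, and hence $\|u^i\|_{L^2(D)}\le|\gamma|\|w\|$. Testing with $w$ then gives
$$\|\nabla w\|^2=k^2n\|w\|^2-\gamma^{-1}\|u^i\|_{L^2(D)}^2.$$
The right-hand side is at most $k^2n\|w\|^2$ if $\gamma>0$, and at most $(k^2n+|\gamma|)\|w\|^2=k^2\|w\|^2$ if $\gamma<0$. Thus
\begin{equation}\label{eq:grad}
\|\nabla w\|\le k\sqrt N\|w\|.
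\end{equation}

Next, a radial function $f(r)$ satisfies $\mathcal Bf=\theta_1f'$ and $\mathcal Kf=-\theta_1f$. Hence $\mathcal Gu^i=-\psi u^i$, where $\psi=\theta_1/r$. Since $w$ and $\mathcal Gw$ vanish off $D$, equation \eqref{eq:w} and the symmetry of $\mathcal G$ give
$$\big((\Delta+k^2n)w,\mathcal Gw\big)=(u^i,\mathcal Gw)=-(\psi u^i,w)=-\big((\Delta+k^2n)w,\psi w\big).$$
The imaginary part of the last expression is $\Im\int\overline w\,\nabla w\cdot\nabla\psi\d x$, and $|\nabla\psi|=r^{-2}$. By Lemma \ref{lem:G},
\begin{equation}\label{eq:ps}
k\int_D\frac{\theta_1}{r^2}\big(|\nabla_\theta w|^2+|w|^2\big)\d x\le\int_D\frac{|w||\nabla w|}{r^2}\d x.
\end{equation}

On $D$ we have $\ell(1-t)\le r\le\ell(1+t)$ and $\theta_1\ge\sqrt{1-t^2}$. Moreover, the azimuthal angle $\varphi$ about the $x_3$ axis satisfies $|\varphi|\le\arcsin t\le\pi t/2$ on $D$. The Poincar\'e inequality on an interval of length $\pi t$ gives
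$$\|\nabla_\theta w\|\ge\|\p_\varphi w\|\ge t^{-1}\|w\|.$$
We insert these bounds and \eqref{eq:grad} into \eqref{eq:ps}, and divide by $k\|w\|^2$. Since $t\le\frac13$, this yields
$$t^{-2}\le\frac{(1+t)^2}{(1-t)^2\sqrt{1-t^2}}\sqrt N\le3\sqrt2\,\sqrt N.$$
This contradicts $t^{-2}\ge9\sqrt N$, and the proof is complete.
\end{proof}

\end{document}
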